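\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Scattering for Hyperbolic Schr\"odinger]{Scattering for the mass-critical hyperbolic Schr\"odinger equation of unbalanced signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mass-critical hyperbolic Schr\"odinger equation of signature $(d_+,d_-)$, where $d_\pm\ge1$ and $d_+\ne d_-$, is globally well-posed and scatters for all data in $L^2$. The result holds for both signs of the nonlinearity and includes every mixed signature in odd dimensions. First, we use Morawetz estimates in null directions to show that a minimal blow-up solution undergoes Lorentz boosts at an exponential rate. Then, we exclude such solutions by unique continuation in a direction which the boosts do not affect.
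\end{abstract}

\maketitle

\section{Introduction}

We study the mass-critical hyperbolic Schr\"odinger equation on $\R^d$,
\begin{equation}\label{HNLS}
i\partial_tu+\tfrac12\Box u=F(u):=\mu|u|^{4/d}u,\qquad u(0)=u_0\in L^2(\R^d),
\end{equation}
where $\mu=\pm1$, $d=d_++d_-$ and
\[
\Box=\partial_1^2+\dots+\partial_{d_+}^2-\partial_{d_++1}^2-\dots-\partial_d^2 .
\]
Operators of signature $(1,1)$ and $(2,1)$ appear in the theory of water waves and in nonlinear optics \cite{SS}. The free flow $S(t)=e^{it\Box/2}$ disperses as in the elliptic case, which gives local well-posedness and small data scattering \cite{GS1}. The energy, however, has no sign, and it does not yield global existence even for smooth data.

Ghidaglia--Saut \cite{GS2} showed that there are no localized traveling waves, while Correia--Figueira \cite{CF} constructed blow-up solutions outside of $L^2$. Global results for small data in quasilinear and partially periodic settings are in \cite{IPT,BSTW}. For large data, Nachman--Regev--Tataru \cite{NRT} proved scattering for the defocusing Davey--Stewartson II equation, using its integrability.

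Dodson--Marzuola--Pausader--Spirn \cite{DMPS} record the conjecture that all $L^2$ solutions of \eqref{HNLS} scatter when $d_+=d_-=1$. Building on Rogers--Vargas \cite{RV}, they prove a profile decomposition and show that a minimal counterexample is almost periodic; see also \cite{BOS} for the linear theory. We prove the statement of this conjecture for every unbalanced signature.

\begin{theorem}\label{Main}
Let $d_+,d_-\ge1$, $d_+\neq d_-$ and $\mu=\pm1$. For every $u_0\in L^2(\R^d)$, equation \eqref{HNLS} has a unique global solution $u\in C_tL^2_x\cap L^{2(d+2)/d}_{t,x}$. It obeys
\[
\|u\|_{L^{2(d+2)/d}(\R\times\R^d)}\le C(\|u_0\|_{L^2}),
\]
and there are $u_\pm\in L^2$ such that $\|u(t)-S(t)u_\pm\|_{L^2}\to0$ as $t\to\pm\infty$.
\end{theorem}

In the elliptic case, the corresponding theorem is due to Dodson \cite{D1,D2}. There, the focusing equation requires the mass to be below that of the ground state. Theorem \ref{Main} shows that, for $d\ge3$, one direction of opposite sign removes this threshold. Our argument does not cover $d_+=d_-$, and in particular it does not cover the planar equation.

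We follow the concentration compactness scheme of Kenig--Merle \cite{KM}, in the mass-critical form of \cite{TVZ,KV}. The required inverse Strichartz inequality is known in the elliptic case \cite{MV,BV} and in the plane \cite{RV,DMPS}. We include a proof of the version we need.

The main difficulty is that the Lorentz group $O(d_+,d_-)$ is not compact. A minimal solution may contract in some null directions and spread in others, and the usual monotonicity formulas do not forbid this. We proceed in two steps.

In the first step, we show that this behavior must occur, at a uniform exponential rate. We use the directional interaction Morawetz functional of Planchon--Vega \cite{PV} in a null direction. There the nonlinearity drops out, and one finds Bony's functional for kinetic equations \cite{Bony}. The frequency truncation is handled by a version of the long-time Strichartz estimate of \cite{D1}. We then obtain exponential rates from the absence of bounded orbits, as in Sacker--Sell \cite{SaS}.

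In the second step, we use the boosts against the solution. Since $d_+\ne d_-$, there is a coordinate $z$ which they do not affect. They force each frequency band in the other variables to carry an exponentially small mass in the distant past and future. Together with the superlinearity of $F$, this makes decay in $z$ improve itself until the solution vanishes. Here we use a division argument of Rellich type \cite{H}, linear Carleman weights as in \cite{KPV,IK}, and an iteration in the manner of Moser.

Section \ref{props} collects the symmetries and the linear estimates. In Section \ref{minimal} we construct minimal solutions. The first step occupies Sections \ref{null} and \ref{lorentz}, and the second step Section \ref{neutral}. We conclude in Section \ref{end}.

\section{Properties of \eqref{HNLS}}\label{props}

Complex conjugation replaces $(d_+,d_-,\mu)$ by $(d_-,d_+,-\mu)$, so we assume that $d_+>d_-\ge1$. In particular $d\geq3$. Let $[x,x']$ be the bilinear form with the same signs as $\Box$. The equation has the following symmetries.

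\begin{enumerate}
\item Phase rotation, translation in space and time, and time reversal $u\mapsto\overline u(-t,x)$.
\item Scaling and Lorentz symmetry: for $\lambda>0$ and $B\in O(d_+,d_-)$,
\[
u\mapsto\lambda^{d/2}u(\lambda^2t,\lambda Bx).
\]
\item Galilean symmetry: for $\xi\in\R^d$,
\[
u\mapsto e^{i[\xi,x]-it[\xi,\xi]/2}u(t,x-t\xi).
\]
\item Pseudo-conformal symmetry: for $\sigma\in\R$ outside the lifespan of $u$,
\begin{equation}\label{PC}
\widetilde u\Big(\frac{-1}{t-\sigma},\frac{x}{t-\sigma}\Big)=|t-\sigma|^{d/2}e^{-\frac{i[x,x]}{2(t-\sigma)}}u(t,x).
\end{equation}
\end{enumerate}

\noindent Each of them preserves the mass $\|u(t)\|_{L^2}^2$ and the space-time norm in Theorem \ref{Main}. Let $\G$ be the group of unitary maps
\[
gf(x)=e^{i\theta}e^{i[\xi,x]}\lambda^{d/2}f(\lambda B(x-p)).
\]
Testing on $C_c^\infty$ shows that $g\to0$ weakly when its parameters leave every compact set. Hence, for compact sets $K_1,K_2\subset L^2\setminus\{0\}$,
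\begin{equation}\label{proper}
\{g\in\G:\ gK_1\cap K_2\neq\emptyset\}\quad\text{is compact}.
\end{equation}

\subsection{Notations}

We set
\[
r=\tfrac{2(d+2)}d,\quad q=\tfrac{2d}{d-2},\quad \kappa=\tfrac r{r'}=1+\tfrac4d,\quad\kappa_1=1+\tfrac2d,\quad\kappa_2=1+\tfrac3d .
\]
We write $\|\cdot\|_a$ for the norm of $L^a(\R^d)$, and $L^a(I)$ for $L^a(I\times\R^d)$. On a time interval $I$, let
\[
X(I)=L^\infty_tL^2_x\cap L^2_tL^q_x,\qquad Y(I)=L^\infty_tL^2_x\cap L^r_{t,x}.
\]
By H\"older's inequality,
\begin{equation}\label{interp}
\|u\|_{L^r}\le\|u\|_{L^\infty L^2}^{2/(d+2)}\|u\|_{L^2L^q}^{d/(d+2)}.
\end{equation}
We fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Sums over $M$ run over $2^{\Z}$.

For $v\in\R^d$, let $x_v=[v,x]$ and $D_v=-iv\cdot\nabla$. Then
\begin{equation}\label{transport}
S(-t)\,x_v\,S(t)=x_v+tD_v .
\end{equation}
We call $v\ne0$ \emph{null} if $[v,v]=0$. In that case $x_v$ and $D_v$ commute. Indeed, we may choose linear coordinates in which $x_v$ is the first variable and $v\cdot\nabla$ is the derivative in the second. Taking the Fourier transform in the second variable, and integrating the squared modulus over the last $d-2$, we associate to $f\in L^2$ the \emph{joint density} $\varrho(y,\eta)\geq0$ of $(x_v,D_v)$. The map $f\mapsto\varrho$ is continuous from $L^2$ to $L^1(\R^2)$.

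\subsection{Some Preliminary Estimates}

The kernel of $S(t)$ is a constant multiple of $|t|^{-d/2}e^{i[x,x]/2t}$. So Keel--Tao \cite{KT} gives, for $t_0\in I$,
\begin{equation}\label{Str}
\|u\|_{X(I)}\lesssim\|u(t_0)\|_2+\|(i\partial_t+\tfrac12\Box)u\|_{L^1L^2+L^2L^{q'}+L^{r'}(I)} .
\end{equation}
The standard local theory \cite{KV,TVZ} uses only \eqref{Str} and H\"older's inequality. It therefore applies to \eqref{HNLS}, and we use it in the following form.

\begin{lemma}\label{Local}
Solutions in $C_tL^2_x\cap L^r_{t,\mathrm{loc}}L^r_x$ are unique and conserve mass. If the $L^r(I)$ norm of $S(t-t_0)u(t_0)$ is small, then $u$ exists on $I\ni t_0$ and is small in $L^r(I)$. A maximal solution with finite $L^r$ norm in one time direction is global and scatters in that direction. Given $\phi\in L^2$ and $\tau\in[-\infty,\infty]$, there is a solution near $\tau$ with $S(-t)u(t)\to\phi$ as $t\to\tau$.

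Moreover, let $U\in C(I;L^2)$ with $\|U\|_{L^r(I)}\le A$, and let
\[
\delta=\|u(t_0)-U(t_0)\|_2+\|(i\partial_t+\tfrac12\Box)U-F(U)\|_{L^{r'}(I)} .
\]
If $\delta$ is small in terms of $A$, then the solution $u$ exists on $I$ and $\|u-U\|_{X(I)}\lesssim_A\delta$. No smallness is needed if $\|u\|_{L^r(I)}\le A$ is already known.
\end{lemma}

We also need local smoothing in a null direction, and a variant of \eqref{Str} with time-dependent multipliers.

\begin{lemma}\label{Smooth}
Let $v$ be null and $(i\partial_t+\frac12\Box)u=f$ on $I\ni t_0$. Assume that $u$ and $f$ have Fourier support in the region $|D_v-\eta|\ge M$. If $\Sigma=\{|x_v-a-\eta t|\le W\}$, then
\[
\|\one_\Sigma u\|_{L^2(I)}\lesssim(W/M)^{1/2}\big(\|u(t_0)\|_2+\|f\|_{L^{r'}(I)}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Smooth}]
By \eqref{transport}, the free flow transports the joint density along straight lines. Each relevant line spends time at most $2W/M$ in $\Sigma$. This proves the case $f=0$. The general case follows from \eqref{Str} and the Christ--Kiselev lemma \cite{CK}, since $r'<2$.
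\end{proof}

\begin{lemma}\label{Mult}
Let $D=-i\partial_1$. Let $m_\tau$ be a measurable family of symbols on $\R$ whose supremum and total variation are at most $A$. Then
\[
\Big\|\int S(t-s)\,m_{t-s}(D)f(s)\,ds\Big\|_{Y(\R)}\lesssim A\|f\|_{L^{r'}(\R)} .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Mult}]
The operator $m_\tau(D)$ is a superposition of projections onto half-lines, so its norm on $L^{r'}_x$ is $O(A)$. The $L^2$ bound at a fixed time now follows from \eqref{Str}. The $L^r$ bound follows from $\|S(\tau)\|_{L^{r'}\to L^r}\lesssim|\tau|^{-2/r}$ and the Hardy--Littlewood--Sobolev inequality.
\end{proof}

\section{Minimal mass blow-up solutions}\label{minimal}

\subsection{An inverse Strichartz inequality}

\begin{proposition}\label{Inverse}
Assume that $\|f_n\|_2\lesssim1$ and $\|S(t)f_n\|_{L^r(\R)}\gtrsim1$. Then, along a subsequence, there are $t_n\in\R$ and $g_n\in\G$ such that $g_n^{-1}S(t_n)f_n$ has a nonzero weak limit in $L^2$.
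\end{proposition}

We use two known facts. The first is the Lorentz space form of the Stein--Tomas theorem \cite[Theorem 1.1]{BS}, which after rescaling gives
\begin{equation}\label{Lor}
\|S(t)f\|_{L^{r,2}(\R\times\R^d)}\lesssim\|f\|_2 .
\end{equation}
The second is Gressman's determinant estimate \cite[Theorem 2]{Gr}, applied to normalized Lebesgue measure: if $A\subset\R^d$ has finite positive measure, then
\begin{equation}\label{Det}
|\det(b_1,\dots,b_d)|\ge c_d|A|\quad\text{on at least half of }A^d .
\end{equation}
In this subsection, implicit constants depend only on those in the hypotheses.

\begin{lemma}\label{Geom}
Assume that $|h|\lesssim\one_E$, $|E|\lesssim1$ and $\int_{|\tau|\simeq1}\|S(\tau)h\|_4^4\,d\tau\gtrsim1$. Then $|E\cap\mathcal O|\gtrsim1$ for some ellipsoid
\begin{equation}\label{ell}
\mathcal O=\{|B(x-p)|\le C\},\qquad B\in O(d_+,d_-),\quad C\simeq1 .
\end{equation}
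\end{lemma}

\begin{proof}[Proof of Lemma \ref{Geom}]
The formula for the kernel and Plancherel's theorem give
\[
|\tau|^{d}\|S(\tau)h\|_4^4=c\iiint h(x)\,\overline{h(x+a)}\,\overline{h(x+b)}\,h(x+a+b)\,e^{i[a,b]/\tau}\,dx\,da\,db .
\]
We integrate in $1/\tau$ against a Gaussian, which turns the phase into $e^{-[a,b]^2/2}$. Hence there is $p$ such that, with $A=E-p$, the set
\[
\Gamma=\{(a,b)\in A^2:\ a+b\in A,\ |[a,b]|\le C\}
\]
has measure $\gtrsim1$. We may discard those $a$ whose fiber $\Gamma_a$ has small measure.

Apply \eqref{Det} to each remaining fiber and use Fubini's theorem. We find $b_1,\dots,b_d$ with determinant $\gtrsim1$ in absolute value, all of which lie in $\Gamma_a$ for a set of $a$ of measure $\gtrsim1$. The parallelepiped
\[
\Pi=\{a:\ |[a,b_j]|\le C\ \text{for all }j\}
\]
then satisfies $|\Pi|\simeq1$ and $|\Gamma\cap(\Pi\times A)|\gtrsim1$.

Next, discard those $b$ whose fiber in $\Pi$ has small measure. For the others, the linear form $[\cdot,b]$ is bounded on a fixed proportion of $\Pi$, and hence on all of $\Pi$. They therefore lie in $\Pi^*=\{b:\sup_{a\in\Pi}|[a,b]|\le C'\}$. The condition $a+b\in A$ gives
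\[
1\lesssim\int_A\one_\Pi*\one_{\Pi^*}\lesssim\sup_x|\Pi\cap(x-\Pi^*)|\le2^d|\Pi\cap\Pi^*| .
\]
By convexity, $\Pi$ lies in a bounded dilate of $\Pi\cap\Pi^*$. So $[\cdot,\cdot]$ is bounded on $\Pi\times\Pi$.

Write $\Pi=T[-1,1]^d$. The form $[T\cdot,T\cdot]$ is bounded, has determinant of size $1$, and has signature $(d_+,d_-)$. It thus equals $[R\cdot,R\cdot]$ with $R$ bounded. We take $B=RT^{-1}$, so that $p+\Pi\subset\mathcal O$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Inverse}]
We drop the index $n$ and set $u=S(t)f$. By \eqref{Lor} and $r>2$, one dyadic level set of $|u|$ carries a fixed part of the $L^r$ norm. After rescaling, the set $E=\{1\le|u|<2\}$ has measure $\simeq1$. Its time slices satisfy $|E_t|\lesssim1$.

Let $h_t=\one_{E_t}u(t)$, and let $\mathcal T$ be any set of times with $\int_{\mathcal T}|E_t|\,dt\ge|E|/2$. Pairing $f$ with $\int_{\mathcal T}S(-t)h_t\,dt$ and using Cauchy--Schwarz, we get
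\[
1\lesssim\iint_{\mathcal T^2}|\langle S(t-s)h_s,h_t\rangle|\,ds\,dt .
\]
The integrand is $O(|E_s|+|E_t|)$ and $O(|t-s|^{-d/2}|E_s||E_t|)$, so we may restrict to $|t-s|\simeq1$. It is also $O(\|S(t-s)h_s\|_4)$. Taking the geometric mean of the last two bounds and using Cauchy--Schwarz, we find $s\in\mathcal T$ for which $h_s$ satisfies the hypotheses of Lemma \ref{Geom}.

Let $m$ be a large constant. We repeat this $m$ times, each time removing from $\mathcal T$ small neighborhoods of the earlier times. We obtain times $s_1,\dots,s_m$, at mutual distances $\gtrsim1/m$, and ellipsoids $\mathcal O_j$ as in \eqref{ell}. The functions $\psi_j=S(-s_j)(\one_{\mathcal O_j}u(s_j))$ satisfy $\langle f,\psi_j\rangle\gtrsim1$, uniformly in $m$. Thus
\[
m^2\lesssim\Big\|\sum_j\psi_j\Big\|_2^2\lesssim m+m^2\max_{j\ne k}|\langle\psi_j,\psi_k\rangle| .
\]
Fix $m$ large and $j\ne k$ with $|\langle\psi_j,\psi_k\rangle|\gtrsim1$. By the dispersive estimate, $\tau=s_j-s_k$ satisfies $|\tau|\simeq1$.

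Using the symmetries, we make $\mathcal O_j$ a ball and center both ellipsoids at the origin. Let $\varphi=S(\tau)(\one_{\mathcal O_k}u(s_k))$, so that
\begin{equation}\label{pair}
|\langle u(s_j),\one_{\mathcal O_j}\varphi\rangle|\gtrsim1 .
\end{equation}
The function $e^{-i[x,x]/2\tau}\varphi$ has Fourier support in an ellipsoid congruent to $\tau^{-1}\mathcal O_k$. If $\ell$ is its shortest axis, Bernstein's inequality in that direction gives $\|\one_{\mathcal O_j}\varphi\|_2\lesssim\ell^{1/2}$. Hence $\ell\gtrsim1$, and since the volume is $\simeq1$, the ellipsoid is bounded. So $\varphi$ is bounded in $H^1(\mathcal O_j)$, and $\one_{\mathcal O_j}\varphi$ converges in $L^2$ along a subsequence. The claim follows from \eqref{pair}.
\end{proof}

\subsection{Compactness modulo symmetries}

Let $M_c$ be the supremum of those $M$ for which all solutions of mass at most $M$ obey a uniform $L^r$ bound. By Lemma \ref{Local}, $M_c>0$, and Theorem \ref{Main} amounts to $M_c=\infty$. \emph{From now on we assume that $M_c<\infty$.}

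A \emph{minimal solution} is a maximal solution of mass $M_c$ whose $L^r$ norm is infinite in both time directions. Let $\mathcal X$ be the set of data of minimal solutions.

\begin{proposition}\label{Compact}
There is a nonempty compact set $\K\subset L^2$ such that $\mathcal X=\G\K$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Compact}]
Let $u_n$ be solutions of mass at most $M_c+o(1)$ whose $L^r$ norms on both sides of a time $\tau_n$ tend to infinity. Such a sequence exists by the definition of $M_c$. We claim that a subsequence of $u_n(\tau_n)$ converges modulo $\G$.

By Lemma \ref{Local} and Proposition \ref{Inverse}, we may assume after applying symmetries that
\[
u_n(\tau_n)=S(\tau_n)(\phi+\phi_n),\qquad\phi\ne0,\quad\phi_n\rightharpoonup0,\quad\tau_n\to\tau\in[-\infty,\infty].
\]
Suppose that $\liminf\|\phi_n\|_2>0$. Then $\phi$ and $\phi_n$ have mass less than $M_c$, uniformly for large $n$. Let $U$ be the solution with $S(-t)U(t)\to\phi$ as $t\to\tau$. Let $U_n$ be the solution with $U_n(\tau_n)=S(\tau_n)\phi_n$. These solutions are global and bounded in $X(\R)$.

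The sequence $U_n$ is precompact in $L^2_{\mathrm{loc}}(\R\times\R^d)$. Indeed, its high frequencies are locally small by Lemma \ref{Smooth}, applied to a basis of null vectors, and its low frequencies are equicontinuous. Any limit $U_\infty\in L^r$ solves
\[
U_\infty(t)=-i\int_\tau^tS(t-s)F(U_\infty(s))\,ds,
\]
and so vanishes by \eqref{Str}. We may thus assume that $U_n\to0$ almost everywhere. We have
\[
|F(U+U_n)-F(U)-F(U_n)|\le\epsilon|U_n|^\kappa+C_\epsilon|U|^\kappa .
\]
By dominated convergence, as in the Brezis--Lieb lemma, the left side tends to zero in $L^{r'}$. Lemma \ref{Local} then bounds $u_n$ in $L^r$, a contradiction.

So $\phi_n\to0$ along a subsequence. If $\tau$ were infinite, $u_n$ would be small in $L^r$ on one side of $\tau_n$. Hence $\tau$ is finite, which proves the claim. The limit lies in $\mathcal X$ by Lemma \ref{Local}.

It follows that $\mathcal X$ is nonempty, closed, and sequentially compact modulo $\G$. Let $\phi_0$ be a Gaussian. The function $\sup_g|\langle f,g\phi_0\rangle|$ is continuous, invariant and positive, so it is at least $2c>0$ on $\mathcal X$. We take $\K=\{f\in\mathcal X:|\langle f,\phi_0\rangle|\ge c\}$. This set is compact because $g\to0$ weakly at infinity.
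\end{proof}

\subsection{Frames}

Let $u$ be a minimal solution with lifespan $(T_-,T_+)$. Divide the lifespan into intervals $J_k=[t_k,t_{k+1})$, $k\in\Z$, with $\|u\|_{L^r(J_k)}=1$. Write $u(t_k)=g_kf_k$ with $f_k\in\K$. We call $u$, together with these choices, a \emph{framed solution}. Let $\xi_k,p_k,\lambda_k,B_k$ be the parameters of $g_k$, and set
\[
p_k(t)=p_k+(t-t_k)\xi_k,\qquad N_v(k)=\lambda_k|B_kv|,\qquad W_v(k)=\lambda_k^{-1}|B_kv| .
\]
Lemma \ref{Local}, the compactness of $\K$ and \eqref{proper} give the following properties, uniformly over all framed solutions and all $v\in\R^d$.

\begin{itemize}
\item[(F1)] $|J_k|\simeq\lambda_k^{-2}$ and $\|u\|_{X(J_k)}\lesssim1$.
\item[(F2)] For $t\in J_k$, we have $u(t)=gf$, where $f$ lies in a fixed compact set and $g$ has parameters $\xi_k,p_k(t),\lambda_k,B_k$. In particular, up to mass $\epsilon$, $u(t)$ lives where $|x_v-[v,p_k(t)]|\le C_\epsilon W_v(k)$, and its Fourier transform where $|D_v-[v,\xi_k]|\le C_\epsilon N_v(k)$.
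\item[(F3)] $\lambda_{k+1}\simeq\lambda_k$, $|B_{k+1}v|\simeq|B_kv|$, and
\[
|[v,\xi_{k+1}-\xi_k]|\lesssim N_v(k),\qquad|[v,p_{k+1}-p_k(t_{k+1})]|\lesssim W_v(k).
\]
\end{itemize}

Let $\Omega$ be the set of framed solutions with $t_0=0$ and $g_0=\mathrm{Id}$, with the topology of convergence of each $(t_k,g_k,f_k)$. For the same reasons, $\Omega$ is compact. A framed solution can be normalized at any index $j$, which gives an element of $\Omega$ with
\begin{equation}\label{shift}
\lambda_k'=\lambda_{j+k}/\lambda_j,\qquad B_k'=B_{j+k}B_j^{-1},\qquad t_k'=\lambda_j^2(t_{j+k}-t_j).
\end{equation}
Taking $j=1$ defines a homeomorphism of $\Omega$, the \emph{shift}.

Finally, if $\sigma\notin(T_-,T_+)$, the function $\widetilde u$ in \eqref{PC} is a minimal solution. By (F1) and (F3), $|t_k-\sigma|\gtrsim\lambda_k^{-2}$. So the quadratic phase in \eqref{PC} has bounded Hessian in the frame $g_k$. By \eqref{proper}, any frames for $\widetilde u$ at the times $\widetilde t_k=-1/(t_k-\sigma)$ satisfy
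\begin{equation}\label{PCframe}
\widetilde\lambda_k\simeq|t_k-\sigma|\lambda_k,\qquad|\widetilde B_kv|\simeq|B_kv| .
\end{equation}

\section{Estimates in a null direction}\label{null}

In this section we fix a framed solution and a null vector $v$. We write $D=D_v$, $N_k=N_v(k)$, $W_k=W_v(k)$ and $\eta_k=[v,\xi_k]$. Let $\varrho(t,y,\eta)$ be the joint density of $u(t)$, and let $\rho_j=\int\eta^j\varrho\,d\eta$. When $Du(t)\in L^2$, we set
\begin{equation}\label{DefM}
\M(t)=\iint\sgn(y-y')\,\rho_1(t,y)\,\rho_0(t,y')\,dy\,dy' .
\end{equation}
By antisymmetry, this does not change if $\rho_1$ is replaced by $\rho_1-\eta_k\rho_0$. The main result of the section is the following.

\begin{proposition}\label{Half}
Assume that $N_k$ is bounded as $k\to+\infty$. Then $K_k=\sum_{j\ge k}N_j$ is finite, and for all $k\in\Z$ and $t\in J_k$,
\begin{equation}\label{HalfEq}
\|(D-\eta_k)u\|_{X(J_k)}\lesssim K_k,\qquad\M(t)\le-cN_k .
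\end{equation}
Consequently, $N_k$ is never bounded on all of $\Z$.
\end{proposition}

\subsection{A long-time Strichartz estimate}

Let $I$ be a finite union of consecutive intervals $J_k$. Sums and extrema over $k$ refer to these intervals, and $K=\sum_kN_k$. On $J_k$ we define
\[
\Delta_hu=(e^{ih(D-\eta_k)}-1)u=e^{-ih\eta_k}u(t,x+hv)-u(t,x),
\]
and we set
\[
\beta(h)=\sup_{|h'|\le h}\|\Delta_{h'}u\|_{X(I)},\qquad\gamma(h)=\sup_{|h'|\le h}\max_k\|\Delta_{h'}u\|_{X(J_k)} .
\]
On $J_k$, $\Delta_hu$ is a difference of two solutions. By Lemma \ref{Local} and (F2),
\begin{equation}\label{modulus}
\|\Delta_hu\|_{X(J_k)}\le\vartheta(|h|N_k),
\end{equation}
where $\vartheta$ is a fixed bounded increasing function with $\vartheta(0+)=0$. We also have
\begin{equation}\label{DiffF}
|\Delta_hF(u)|\lesssim\big(|u(t,x)|^{4/d}+|u(t,x+hv)|^{4/d}\big)|\Delta_hu| .
\end{equation}

Suppose that $Q$ acts on $J_k$ as $m_k(D)$. We say that $Q$ is \emph{adapted to $M$} if $m_k(\eta_k)=0$ and $m_k(\eta_k+M\cdot)$ is the sum of a bounded constant and a function in a bounded subset of $C_c^\infty$. In this case
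\[
|Qf|\lesssim\int|\Delta_hf|\,M(1+M|h|)^{-3}\,dh .
\]
The norms of $\Delta_hu$ are subadditive in $h$. Together with \eqref{DiffF}, this gives
\begin{equation}\label{adapted}
\begin{split}
\|Qu\|_{X(I)}+\|QF(u)\|_{L^2L^{q'}(I)}&\lesssim\beta(1/M),\\
\|Qu\|_{X(J_k)}+\|QF(u)\|_{L^{r'}(J_k)}&\lesssim\gamma(1/M).
\end{split}
\end{equation}

\begin{lemma}\label{LT}
For all $h>0$,
\[
\beta(h)\lesssim\min_k\vartheta(hN_k)+hK+K^{1/2}\sum_M\min(1,hM)\,M^{-1/2}\,\gamma(1/M).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LT}]
The right side increases with $h$, so it suffices to estimate $\Delta_hu$. By (F3), its jumps at the times $t_k$ have total size $O(hK)$ in $L^2$. Hence \eqref{Str} gives
\[
\|\Delta_hu\|_{X(I)}\lesssim\min_k\vartheta(hN_k)+hK+\|\Delta_hF(u)\|_{L^2L^{q'}(I)} .
\]
Let $\Sigma_k=\{|x_v-[v,p_k(t)]|\le C_\epsilon W_k\}$. By (F2), on $J_k$ we can split $|u|^{4/d}=V_1+V_2$, where $\|V_1\|_{d/2}\le\epsilon$, $\|V_2\|_d\lesssim_\epsilon\lambda_k$, and $V_2$ is supported in $\Sigma_k$. Since $v$ is null, $\Sigma_k$ is invariant under translation by $hv$. So \eqref{DiffF} gives
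\[
\|\Delta_hF(u)\|_{L^2L^{q'}(J_k)}\lesssim\epsilon\|\Delta_hu\|_{L^2L^q(J_k)}+C_\epsilon\lambda_k\|\one_{\Sigma_k}\Delta_hu\|_{L^2(J_k)} .
\]
Decompose $u$ into pieces with $|D-\eta_k|\simeq M$, and note that $\one_{\Sigma_k}$ commutes with $D$. Using Lemma \ref{Smooth}, \eqref{adapted} and $\lambda_k^2W_k=N_k$, we get
\[
\lambda_k\|\one_{\Sigma_k}\Delta_hu\|_{L^2(J_k)}\lesssim_\epsilon N_k^{1/2}\sum_M\min(1,hM)\,M^{-1/2}\,\gamma(1/M).
\]
We sum the squares over $k$ and fix $\epsilon$ small enough to absorb the first term.
\end{proof}

\subsection{A Morawetz estimate}

Let $\eta_*$ be one of the $\eta_k$, and let $\chi_H(\eta)=\chi((\eta-\eta_*)/H)$. Define $\rho_j^H$ and $\M_H$ as above, with $\chi_H\varrho$ in place of $\varrho$.

\begin{lemma}\label{Mor}
If $H/K$ exceeds a fixed constant, then $|\M_H|\lesssim H\gamma(1/H)$ on $I$. Moreover, for $t'<t''$ in the closure of $I$,
\[
\M_H(t'')-\M_H(t')\ge c\sum_{J_k\subset[t',t'']}N_k-CH\beta(1/H)^2 .
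\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Mor}]
Let $P=\chi_H(D)$ and $Q=1-\chi_{H/2}(D)$. By (F3), $|\eta_k-\eta_*|\lesssim K$. So $1-P$, $Q$ and $H^{-1}(D-\eta_k)P$ are adapted to $H$. In particular, on $J_k$,
\begin{equation}\label{momentum}
\|\rho_1^H-\eta_k\rho_0^H\|_{L^1_y}\le\|u\|_2\|(D-\eta_k)Pu\|_2\lesssim H\gamma(1/H),
\end{equation}
which gives the bound on $\M_H$.

By \eqref{transport}, we have in the sense of distributions
\begin{equation}\label{cons}
\partial_t\rho_j^H+\partial_y\rho_{j+1}^H=\mathcal E_j,\qquad\int\phi\,\mathcal E_j\,dy=2\im\langle F(u),\phi(x_v)D^jPu\rangle,
\end{equation}
for $j=0,1$ and real bounded $\phi$. Now $\phi(x_v)$ commutes with $D$, and $F(u)\overline u$ is real. Also, $\im(F(w)\overline{Dw})$ is a derivative in the direction $v$, along which $\phi(x_v)$ is constant. Therefore
\begin{align*}
\int\phi\,\mathcal E_0\,dy&=-2\im\langle QF(u),\phi(x_v)(1-P)u\rangle,\\
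\int\phi\,(\mathcal E_1-\eta_k\mathcal E_0)\,dy&=2\im\langle F(u)-F(Pu),\phi(x_v)(D-\eta_k)Pu\rangle .
\end{align*}
Since $\|F(u)-F(Pu)\|_{q'}\lesssim\|(1-P)u\|_q$, \eqref{adapted} yields
\begin{equation}\label{errors}
\sum_k\int_{J_k}\int\big(H|\mathcal E_0|+|\mathcal E_1-\eta_k\mathcal E_0|\big)\,dy\,dt\lesssim H\beta(1/H)^2 .
\end{equation}

Replace $\sgn y$ by $\phi_\ell(y)=\tanh(y/\ell)$ in the definition of $\M_H$, and differentiate using \eqref{cons}. On $J_k$ we use $\rho_1^H-\eta_k\rho_0^H$ in place of $\rho_1^H$. By \eqref{momentum} and \eqref{errors}, the source terms contribute $O(H\beta(1/H)^2)$ after integration in time. The transport terms give
\begin{equation}\label{Bony}
\frac12\int_{\R^4}\phi_\ell'(y-y')\,(\eta-\eta')^2\,(\chi_H\varrho)(y,\eta)\,(\chi_H\varrho)(y',\eta')\ \ge0 .
\end{equation}
We claim that on $J_k$ the lower limit of \eqref{Bony} as $\ell\to0$ is $\gtrsim N_k^2/W_k\simeq N_k/|J_k|$. The lemma then follows from Fatou's lemma.

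To prove the claim, center $y$ and $\eta$ and rescale them by $W_k$ and $N_k$. Any two null vectors of length one differ by an element of $O(d_+)\times O(d_-)$. So by (F2), $\varrho$ now lies in a fixed compact subset of $L^1(\R^2)$. For a fixed large $C$, the function $\varrho_*=\one_{[-C,C]^2}\min(\varrho,C)$ has integral at least $M_c/2$. If $H/K$ is large, then $\varrho_*\le\chi_H\varrho$. Let $\rho_*=\int\varrho_*\,d\eta$. As $\varrho_*$ is bounded,
\[
\int(\eta-\eta')^2\varrho_*(y,\eta)\,d\eta\gtrsim\rho_*(y)^3\qquad\text{for every }\eta' .
\]
The lower limit is therefore $\gtrsim\int\rho_*^4\,dy\gtrsim1$.
\end{proof}

\subsection{Proof of Proposition \ref{Half}}

Suppose that $K_0=\infty$. Take $I=[t_0,t_n)$ and $H=AK$, with $A$ a large constant, and let $n\to\infty$. By \eqref{modulus}, $\gamma(h)\to0$ as $h\to0$, uniformly in $n$. Lemma \ref{LT} and dominated convergence give $\beta(1/H)\lesssim A^{-1}+o(1)$. Lemma \ref{Mor} then gives $K\lesssim K/A+o(K)$, which is false for large $A$.

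So $K_k<\infty$ and $N_j\to0$. Lemma \ref{LT} passes to the limit $I=[t_k,T_+)$, with $K=K_k$ and without its first term. We apply it three times, using $\gamma\lesssim\min(1,\beta)$. For $hK\le1$, we obtain in turn
\[
\beta(h)\lesssim(hK)^{1/2}\le(hK)^{1/4},\qquad\beta(h)\lesssim(hK)^{3/4},\qquad\beta(h)\lesssim hK .
\]
The last bound gives the first part of \eqref{HalfEq}.

Now let $H\to\infty$ in Lemma \ref{Mor}. The error is $O(K^2/H)$ and disappears. Since $|\M|\lesssim K_j$ on $J_j$, we have $\M(t'')\to0$ as $t''\to T_+$. Thus $\M\le-cN_{k+1}$ on $J_k$, which by (F3) is the second part of \eqref{HalfEq}.

If $N_k$ were also bounded as $k\to-\infty$, time reversal would give $\M>0$. This proves the last assertion. \qed

\section{The Lorentz parameter}\label{lorentz}

We now show that $B_k$ is uniformly hyperbolic away from a subspace of dimension $d_+-d_-$. A subspace is \emph{isotropic} if $[\cdot,\cdot]$ vanishes on it.

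\begin{proposition}\label{Split}
For every framed solution there are isotropic subspaces $E^s$ and $E^u$ of dimension $d_-$ with the following properties.
\begin{enumerate}
\item If $v\in E^s$ and $j\ge k$, or if $v\in E^u$ and $j\le k$, then
\begin{equation}\label{decay}
N_v(j)\lesssim e^{-c|j-k|}N_v(k),\qquad W_v(j)\lesssim e^{-c|j-k|}W_v(k).
\end{equation}
\item For each $k$ there are $v\in E^s$ and $v'\in E^u$ with $|B_kv|=|B_kv'|=1$ and $|[v,v']|\gtrsim1$.
\item The space $E^0=(E^s\oplus E^u)^\perp$ has dimension $d_+-d_-$, and $|B_kv|^2\simeq[v,v]$ for all $v\in E^0$ and all $k$.
\item After a Galilean transformation and a translation with parameters in $E^s\oplus E^u$, we have for all $v\in E^s\cup E^u$ and all $k$,
\begin{equation}\label{weights}
\|D_vu\|_{X(J_k)}\lesssim N_v(k),\qquad\|x_vu\|_{L^\infty L^2(J_k)}\lesssim W_v(k).
\end{equation}
\end{enumerate}
\end{proposition}

We start with an elementary form of the argument in \cite{SaS}.

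\begin{lemma}\label{Convex}
Let $\mathcal N\subset(0,\infty)^{\Z}$ be invariant under shifts and under multiplication by positive constants. Assume that $\{n\in\mathcal N:n_0=1\}$ is compact and that no element of $\mathcal N$ is bounded. Then, for $n\in\mathcal N$ and $k_0\le k\le k_1$,
\begin{equation}\label{convex}
n_k\lesssim e^{-c(k-k_0)}n_{k_0}+e^{-c(k_1-k)}n_{k_1} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Convex}]
By compactness, $n_{k+1}\simeq n_k$, and there is $L$ such that $\max_{|j-k|\le L}n_j>2n_k$ for all $n$ and $k$. Starting from $k$, we make steps of length at most $L$, each of which at least doubles the value. We stop when we are within $L$ of $k_0$ or $k_1$. This gives \eqref{convex}.
\end{proof}

To take the pseudo-conformal symmetry into account, we set
\[
A_k=\begin{pmatrix}\lambda_k&\lambda_kt_k\\0&\lambda_k^{-1}\end{pmatrix}\in SL_2(\R).
\]
Under \eqref{shift}, these matrices transform as $A_k'=A_{j+k}A_j^{-1}$.

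\begin{lemma}\label{Stable}
Let $v$ be null, $\omega\in\R^2\setminus\{0\}$ and $n_k=|B_kv||A_k\omega|$. Then \eqref{convex} holds, with uniform constants. If $n_k$ is bounded as $k\to+\infty$, then \eqref{decay} holds for all $j\ge k$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Stable}]
Since $\Omega$ is compact, \eqref{convex} follows from Lemma \ref{Convex} once we know that no such sequence is bounded. Let $\omega=(a,b)$, so that $n_k\ge|a+bt_k|N_v(k)$. When $b\ne0$, let $\sigma=-a/b$. If $b=0$ or $\sigma\in(T_-,T_+)$, then $|a+bt_k|$ is bounded below for large $|k|$, and we apply Proposition \ref{Half} to $u$. Otherwise we apply it to $\widetilde u$, using \eqref{PCframe}.

For the second claim we use the notation of Section \ref{null}. Assume first that $N_k$ is bounded as $k\to+\infty$. Take $\omega=(1,0)$ and let $k_1\to\infty$ in \eqref{convex}. This gives the first part of \eqref{decay}, and hence $K_k\lesssim N_k$. For the second part, consider
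\[
\mathcal I(t)=\iint\min(|y-y'|,R)\,\rho_0(t,y)\rho_0(t,y')\,dy\,dy' .
\]
Letting $H\to\infty$ in \eqref{cons} gives $\partial_t\rho_0+\partial_y\rho_1=0$. So on $J_j$,
\[
\tfrac12\mathcal I'=\M-\iint_{|y-y'|\ge R}\sgn(y-y')\,(\rho_1-\eta_j\rho_0)(y)\,\rho_0(y')\,dy\,dy' .
\]
By Cauchy--Schwarz, \eqref{HalfEq} and (F2), the last integral is $o(N_j)$ as $R/W_j\to\infty$. Fix $l\ge k$ and take $R=R_0\max_{k\le j\le l}W_j$, with $R_0$ a large constant. Then $\mathcal I'\le-cN_j$ on $J_j$ for $k\le j\le l$. Since $N_j|J_j|\simeq W_j$ and $\mathcal I\geq0$, we get
\[
\sum_{j=k}^lW_j\lesssim\mathcal I(t_k)\le\epsilon R+C_\epsilon W_k,
\]
where we used (F2) again. For small $\epsilon$ we may absorb $\epsilon R$. Thus $\sum_{j\ge k}W_j\lesssim W_k$ for every $k$, which implies the second part of \eqref{decay}.

It remains to show that $N_k$ is bounded as $k\to+\infty$ whenever $n_k$ is. This is clear unless $\sigma=T_+$. In that case $\widetilde N_k\simeq|t_k-\sigma|N_k$ is bounded as $k\to+\infty$, so \eqref{decay} holds for $\widetilde u$. By (F1), for $k\ge0$,
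\[
N_k\simeq|\widetilde t_k|\widetilde N_k\lesssim\widetilde N_k\Big(|\widetilde t_0|+\sum_{j=0}^{k-1}\frac{\widetilde W_j}{\widetilde N_j}\Big)\lesssim|\widetilde t_0|\widetilde N_0+\sum_{j\ge0}\widetilde W_j<\infty. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Split}]
We may assume that $u\in\Omega$. By the Cartan decomposition, $B_l$ is a product of $d_-$ commuting boosts, up to factors in $O(d_+)\times O(d_-)$ on both sides. So there is an isotropic subspace $E_l$ of dimension $d_-$ on which $|B_lv|\le|v|$. There is also a unit vector $\omega_l$ with $|A_l\omega_l|\le1$. By \eqref{convex},
\[
|B_kv||A_k\omega_l|\lesssim|v|\qquad\text{for }v\in E_l,\ 0\le k\le l .
\]
Let $(E^s,\omega)$ be a limit point of $(E_l,\omega_l)$ as $l\to+\infty$. Lemma \ref{Stable} gives \eqref{decay} on $E^s$. We obtain $E^u$ by time reversal. This proves (1).

Since $|B_kv|^2=N_v(k)W_v(k)$, there is a fixed $L$ such that $B_{k+L}B_k^{-1}$ contracts $B_kE^s$ and expands $B_kE^u$ by a factor of at least $2$. This matrix is bounded, by (F3). So the angle between $B_kE^s$ and $B_kE^u$ is bounded below.

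Now let $E,E'$ be any two isotropic subspaces of the maximal dimension $d_-$ with $E\cap E'=0$. By maximality, a null vector orthogonal to $E$ lies in $E$. So $[\cdot,\cdot]$ puts $E$ and $E'$ in duality. Their sum has signature $(d_-,d_-)$, and the form is positive definite on its orthogonal complement. Pairs whose angle is bounded below form a compact set, so these facts hold uniformly for $(B_kE^s,B_kE^u)$. This proves (2) and (3).

By (F3) and \eqref{decay}, $[v,\xi_k]$ converges as $k\to+\infty$ for $v\in E^s$, and as $k\to-\infty$ for $v\in E^u$. The limits are linear in $v$, and the form is nondegenerate on $E^s\oplus E^u$. So a Galilean transformation with parameter in this space makes them vanish. Then $|[v,\xi_k]|\lesssim N_v(k)$, and \eqref{HalfEq} gives the first bound in \eqref{weights}. In the same way, after a translation, $|[v,p_k(t)]|\lesssim W_v(k)$ on $J_k$.

Let $v\in E^s$ and $\phi=\min(|x_v|,R)$. By (F2), $\|\phi u(t)\|_2\to0$ as $t\to T_+$. The continuity equation shows that the derivative of this norm is bounded by $\|D_vu\|_2$. For $t\in J_k$, we conclude that
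\[
\|\phi u(t)\|_2\lesssim\sum_{j\ge k}N_v(j)|J_j|\lesssim W_v(k).
\]
We let $R\to\infty$, and argue in the same way for $E^u$.
\end{proof}

\section{Unique continuation in a neutral direction}\label{neutral}

We call a vector $\ee$ \emph{neutral} if $[\ee,\ee]=1$ and $\sup_k|B_k\ee|<\infty$. Neutral vectors exist by Proposition \ref{Split}(3). This is where we use that $d_+\ne d_-$. Since $|[\ee,v]|\le|B_k\ee||B_kv|$, every neutral vector lies in $E^0$.

We fix a neutral vector and write $z=[\ee,x]$. We say that $u$ is \emph{confined} if $\inf_k\lambda_k>0$ and
\begin{gather}
\lim_{Z\to\infty}\sup_t\|\one_{|z|>Z}\,u(t)\|_2=0,\label{C1}\\
\lim_{\delta\to0}\sup_t\|\one_{Z-\delta\le|z|\le Z}\,u(t)\|_2=0\quad\text{for every }Z>0.\label{C2}
\end{gather}

\begin{proposition}\label{NoConf}
No framed solution is confined.
\end{proposition}

After a Lorentz transformation, $\ee$ is the first basis vector and $x=(z,x')$. We write $D=-i\partial_z$. We may also assume \eqref{weights}, since that normalization does not affect $z$.

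\subsection{Localization in time}

Fix $k$, and let $v,v'$ be as in Proposition \ref{Split}(2). For $R\ge2$, set
\[
P_R=\big(1-\chi(RD_v/\lambda_k)\big)\big(1-\chi(RD_{v'}/\lambda_k)\big).
\]
This is convolution in $x'$ with a measure of bounded total variation. It commutes with $S(t)$ and with functions of $z$. The next lemma says that $P_R$ acts on $u$ like a cutoff to a neighborhood of $J_k$.

\begin{lemma}\label{Proj}
Let $\alpha=1/(d+2)$. For all $j\in\Z$,
\begin{gather}
\|P_Ru\|_{L^\infty L^2(J_j)}+\|P_RF(u)\|_{L^{r'}(J_j)}\lesssim\min(1,Re^{-c|j-k|}),\label{P1}\\
\|(1-P_R)u\|_{Y(J_k)}\lesssim R^{-\alpha}.\label{P2}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Proj}]
We have $\|P_Rf\|_a\lesssim R\lambda_k^{-1}\|D_vf\|_a$ and $|D_vF(u)|\lesssim|u|^{4/d}|D_vu|$. So \eqref{weights} and \eqref{decay} give \eqref{P1} for $j\ge k$. For $j\le k$ we use $v'$.

Along a line in the direction $v$, the function $x_{v'}$ has slope $[v,v']$. Bernstein's inequality from $L^1$ to $L^2$ on each such line, followed by Cauchy--Schwarz, gives
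\[
\|\chi(RD_v/\lambda_k)u\|_2\lesssim R^{-1/2}\|(1+\lambda_k|x_{v'}|)u\|_2\lesssim R^{-1/2}\quad\text{on }J_k .
\]
The same holds with $v$ and $v'$ exchanged. We conclude by \eqref{interp}.
\end{proof}

\subsection{Two ways of improving decay}

The first lemma does not assume that $u$ is confined.

\begin{lemma}\label{Step}
There are constants $C_1$ and $n_0$ with the following property. Let $n\ge n_0$ and $Z\geq0$, and let $I$ be the union of the $J_j$ with $|j-k|\le C_1n$. Assume that $\|\one_{|z|>Z}\,u\|_{L^r(J_j)}\le e^{-n}$ for these $j$. Then
\[
\big\|\one_{|z|>Z+C_1\sqrt{n|I|}}\;u\big\|_{Y(J_k)}\le e^{-\kappa_1n}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Step}]
By symmetry, we consider only $z>0$. Let $t_-<t_+$ be the endpoints of $I$, and set
\[
T=|I|,\qquad R=e^{\kappa n/\alpha},\qquad U=P_Ru,\qquad f=P_RF(u).
\]
If $C_1$ is large, Lemma \ref{Proj} and the hypothesis give
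\begin{equation}\label{small}
\|u-U\|_{Y(J_k)}+\|U(t_\pm)\|_2+\|\one_{z>Z}f\|_{L^{r'}(I)}\lesssim ne^{-\kappa n},\qquad\|f\|_{L^{r'}(I)}\lesssim n .
\end{equation}
Define $\nu>0$ by $\nu^2T/2=n/d$. Let $\Phi$ be the distribution function of the standard Gaussian, extended to an entire function, and set
\[
\Pi_\pm=\Phi\big(\pm\sqrt T(D-i\nu)\big).
\]
Then $\Pi_++\Pi_-=1$. Both symbols have supremum and variation at most $e^{\nu^2T/2}=e^{n/d}$. We solve for $\Pi_\pm U$ starting from $t_\pm$:
\[
U(t)=\sum_\pm\Big(S(t-t_\pm)\Pi_\pm U(t_\pm)-i\int_{t_\pm}^tS(t-s)\Pi_\pm f(s)\,ds\Big).
\]
By Lemma \ref{Mult} and \eqref{small}, the terms $U(t_\pm)$ and $\one_{z>Z}f$ contribute $O(ne^{n/d-\kappa n})$ in $Y(I)$.

For $\one_{z\le Z}f$ we conjugate by $e^{\nu z}$. When $0\le\mp\tau\le T$, the symbol of $S(\tau)\Pi_\pm$ is holomorphic and bounded for $0\le\im\zeta\le\nu$, where $\zeta$ is dual to $z$. Hence
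\[
e^{\nu z}S(\tau)\Pi_\pm e^{-\nu z}=S(\tau)\,e^{i\tau\nu^2/2}\,e^{\nu\tau D}\,\Phi(\pm\sqrt TD).
\]
The function $e^{\nu\tau\zeta}\Phi(\pm\sqrt T\zeta)$ is log-concave and bounded by $e^{\nu^2T/2}$. So its variation is at most $2e^{n/d}$. We use
\[
\one_{z>Z+\ell}\le e^{-\nu\ell}e^{\nu(z-Z)},\qquad e^{\nu(z-Z)}\one_{z\le Z}\le1 .
\]
By Lemma \ref{Mult}, the contribution of $\one_{z\le Z}f$ in the region $z>Z+\ell$ is $O(ne^{n/d-\nu\ell})$. We take $\ell=\kappa n/\nu\le C_1\sqrt{nT}$. The total is $O(ne^{-\kappa_2n})$, which is small enough when $n_0$ is large.
\end{proof}

The second lemma is linear. The decay of $U$ in $z$ is part of its conclusion, and the constant does not depend on $\nu$ or $\delta$.

\begin{lemma}\label{Rellich}
Let $U\in C(\R;L^2)$ solve $(i\partial_t+\frac12\Box)U=f$, with $\|U(t)\|_2\to0$ as $t\to\pm\infty$. Let $\nu>0$, and assume that $e^{\delta|t|+(\nu+\delta)|z|}f\in L^{r'}(\R)$ for some $\delta>0$. Then
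\[
\|e^{\nu|z|}U\|_{L^r(\R)}\lesssim\|e^{\nu|z|}f\|_{L^{r'}(\R)} .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Rellich}]
Let $\psi(t,x')$ be a free solution in the variables $x'$ with Schwartz data. Let $U_\psi(t,z)$ and $f_\psi(t,z)$ be the inner products of $U$ and $f$ with $\psi$ in $x'$. Then $(i\partial_t+\frac12\partial_z^2)U_\psi=f_\psi$. After decreasing $\delta$, we have $e^{\delta|t|+(\nu+\delta)|z|}f_\psi\in L^1(\R^2)$. For real $\zeta$, Duhamel's formula from $\pm\infty$ gives two expressions,
\[
\widehat{U_\psi}(t,\zeta)=H_\pm(\zeta):=-i\int_{\pm\infty}^te^{-i(t-s)\zeta^2/2}\,\widehat{f_\psi}(s,\zeta)\,ds .
\]
The function $H_\pm$ is holomorphic and bounded on
\[
\{|\im\zeta|<\nu+\delta,\ \ \mp\re\zeta\,\im\zeta<\delta\}.
\]
These two sets cover the strip $|\im\zeta|<\nu+\delta$. Their intersection is connected and contains $\R$, so $H_+=H_-$ there. Thus $\widehat{U_\psi}(t,\cdot)$ extends to a bounded holomorphic function on the strip.

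We test against $C_c^\infty(\R)$ and move the contour to $\im\zeta=\nu$. On this line we use $H_\pm$ where $\pm\re\zeta>0$. Since $\psi$ is arbitrary, we obtain
\[
e^{\nu z}U(t)=\int S(t-s)\,m_{t-s}(D)\big(e^{\nu z}f(s)\big)\,ds,
\]
where $m_\tau(\zeta)=-i\sgn(\tau)\,e^{i\tau\nu^2/2}e^{\nu\tau\zeta}\one_{\tau\zeta<0}$. Lemma \ref{Mult} applies with $A=2$. The weight $e^{-\nu z}$ is treated in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{NoConf}}

Assume that $u$ is confined. By (F1), $\sup_j|J_j|<\infty$. Let
\[
m(Z)=\sup_k\|\one_{|z|>Z}\,u\|_{L^r(J_k)},\qquad b(\nu)=\sup_k\|e^{\nu|z|}u\|_{L^r(J_k)} .
\]
By \eqref{C1} and \eqref{interp}, $m(Z)\to0$ as $Z\to\infty$. By Lemma \ref{Step}, if $n\ge n_0$ and $m(Z)\le e^{-n}$, then $m(Z+Cn)\le e^{-\kappa_1n}$. Iterating, we see that $m$ decays exponentially. So $b(\nu)<\infty$ for some $\nu>0$.

We claim that, with $C$ independent of $\nu$,
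\begin{equation}\label{Moser}
b(\kappa_1\nu)\le C\,b(\nu)^{\kappa_1}.
\end{equation}
Assume that $b(\nu)<\infty$ and fix $k$. We have $\|e^{\kappa\nu|z|}F(u)\|_{L^{r'}(J_j)}\le b(\nu)^\kappa$. Interpolating with \eqref{P1}, we get for $0\le s<\kappa$,
\[
\|e^{s\nu|z|}P_RF(u)\|_{L^{r'}(J_j)}\lesssim b(\nu)^s\min(1,Re^{-c|j-k|})^{1-s/\kappa}.
\]
Extend $P_Ru$ and $P_RF(u)$ by zero outside the lifespan. By \eqref{P1}, $P_Ru$ remains a continuous solution and vanishes at $\pm\infty$. Moreover, $|t|=O(1+|j|)$ on $J_j$. Taking $s\in(\kappa_2,\kappa)$, we see that Lemma \ref{Rellich} applies with $\kappa_2\nu$ in place of $\nu$. Taking $s=\kappa_2$ and summing over $j$, we get
\[
\|e^{\kappa_2\nu|z|}P_Ru\|_{L^r(\R)}\lesssim b(\nu)^{\kappa_2}\log R .
\]
On $J_k$, write $u=P_2u+\sum_R(P_{2R}-P_R)u$, with $R\ge2$ dyadic. By \eqref{P2} and H\"older's inequality,
\[
\|e^{\kappa_1\nu|z|}u\|_{L^r(J_k)}\lesssim\sum_R\big(b(\nu)^{\kappa_2}\log R\big)^{\kappa_1/\kappa_2}R^{-\alpha(1-\kappa_1/\kappa_2)}\lesssim b(\nu)^{\kappa_1}.
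\]
This proves \eqref{Moser}.

Iterating \eqref{Moser} gives $b(\kappa_1^l\nu)\le(C'b(\nu))^{\kappa_1^l}$ for all $l$, with $C'$ independent of $\nu$. Hence $u$ vanishes almost everywhere on the set $\{e^{\nu|z|}>C'b(\nu)\}$. The essential supremum $Z$ of $|z|$ on $\{u\ne0\}$ is therefore finite. It is positive, since $u\ne0$, and
\[
1\le C'e^{-\nu Z}b(\nu)\qquad\text{for all }\nu>0 .
\]
On the other hand, for every $\delta>0$,
\[
e^{-\nu Z}b(\nu)\le e^{-\nu\delta}+\sup_k\|\one_{Z-\delta\le|z|\le Z}\,u\|_{L^r(J_k)} .
\]
We let $\nu\to\infty$ and then $\delta\to0$. By \eqref{C2} and \eqref{interp}, the right side tends to zero. This is a contradiction. \qed

\section{Proof of Theorem \ref{Main}}\label{end}

We show that, if $M_c<\infty$, there is a confined framed solution. This contradicts Proposition \ref{NoConf}.

Given a framed solution and a neutral vector $\ee$, write
\[
w_k=\lambda_k^{-1},\qquad z_k(t)=[\ee,p_k(t)]=a_k+\zeta_kt .
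\]
Since $|B_k\ee|\simeq1$, (F2) says that on $J_k$ the mass is concentrated where $|z-z_k(t)|\lesssim w_k$. By (F3),
\begin{equation}\label{center}
|z_{k+1}(t)-z_k(t)|\lesssim w_k+|t-t_{k+1}|/w_k\qquad\text{for all }t\in\R .
\end{equation}
We distinguish two cases, according to whether or not
\begin{equation}\label{subexp}
\lim_{l\to\infty}\frac1l\,\sup_\Omega|\log\lambda_l|=0 .
\end{equation}

\subsection{Exponential variation of the scale}

Assume that \eqref{subexp} fails. By \eqref{shift}, $\log\lambda_l$ is a Birkhoff sum of the continuous function $\log\lambda_1$ on $\Omega$. A weak limit of empirical measures is then a shift-invariant probability measure for which $\log\lambda_1$ has nonzero mean. By Birkhoff's ergodic theorem, there is a framed solution with
\[
w_k=e^{\Lambda k+o(|k|)}\qquad\text{as }k\to\pm\infty,
\]
where $\Lambda\neq0$. After time reversal, $\Lambda>0$. By (F1), after a translation in time, the lifespan is $(0,\infty)$ and $t_k=e^{2\Lambda k+o(|k|)}$.

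By \eqref{center},
\[
|\zeta_{k+1}-\zeta_k|\le e^{-\Lambda k+o(|k|)},\qquad|a_{k+1}-a_k|\le e^{\Lambda k+o(|k|)} .
\]
So $\zeta_k$ converges as $k\to+\infty$, and $a_k$ converges as $k\to-\infty$. A Galilean transformation and a translation along $\ee$ make both limits zero. Summing the increments, we find that for $t\in J_k$,
\[
|z_k(t)|+w_k\le t^{1/2+o(1)}\qquad\text{as }k\to\pm\infty .
\]
After division by $1+t$, this tends to zero at both ends of the lifespan.

Apply \eqref{PC} with $\sigma=-1$. By \eqref{PCframe}, $\ee$ is neutral for $\widetilde u$, and $\widetilde\lambda_k\to\infty$ as $|k|\to\infty$. The mass of $\widetilde u$ concentrates on the hyperplane $z=0$ at both ends of its lifespan. Together with continuity in $L^2$, this gives \eqref{C1} and \eqref{C2}. So $\widetilde u$ is confined.

\subsection{Subexponential variation of the scale}

Assume now that \eqref{subexp} holds. Then $w_k$ is bounded for some framed solution. Otherwise Lemma \ref{Convex} would give $\max(w_{-l},w_l)\gtrsim e^{cl}w_0$, contrary to \eqref{subexp}. We fix such a solution, with $t_0=0$. It remains to control its center.

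Let
\[
m(Z)=\sup_k\|\one_{|z-z_k(t)|>Zw_k}\,u\|_{Y(J_k)} .
\]
By (F2) and \eqref{interp}, $m(Z)\to0$ as $Z\to\infty$. Let $I$ be as in Lemma \ref{Step}. By \eqref{subexp} and \eqref{center}, uniformly for $k\in\Z$, $|j-k|\le C_1n$ and $t\in I$,
\[
w_j+\sqrt{n|I|}+|z_j(t)-z_k(t)|\le e^{o(n)}w_k .
\]
We apply Lemma \ref{Step} in the Galilean frame in which $z_k(t)=0$. For $Z\ge1$ and $n\ge n_0$, it shows that
\[
m(Z)\le e^{-n}\quad\Longrightarrow\quad m(e^{o(n)}Z)\le e^{-\kappa_1n}.
\]
Iterating, we see that $m$ decays faster than any power. In particular,
\begin{equation}\label{variance}
\|(z-z_k(t))u(t)\|_2\lesssim w_k\qquad\text{for }t\in J_k .
\end{equation}

Since $zu(0)\in L^2$, we may use Lemma \ref{Local} to compare $u$ with its small Galilean transforms along $\ee$. This shows that $(z-tD_\ee)u\in X$ on compact time intervals. By \eqref{variance}, it follows that $D_\ee u(t)\in L^2$ for $t\ne0$. Comparing $u$ with its translates, we get $D_\ee u\in X$ on compact time intervals.

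If $A$ is either $D_\ee$ or $z-tD_\ee$, then $A$ commutes with $i\partial_t+\frac12\Box$, and
\[
\frac{d}{dt}\langle Au,u\rangle=2\im\langle F(u),Au\rangle=0 .
\]
Hence $\langle zu,u\rangle$ is an affine function of $t$. After a Galilean transformation and a translation along $\ee$, it vanishes. Then \eqref{variance} gives $|z_k(t)|\lesssim w_k$, and so
\[
\|zu(t)\|_2\lesssim w_k\qquad\text{for }t\in J_k .
\]
Since $w_k$ is bounded, we have $\inf_k\lambda_k>0$ and \eqref{C1}.

To check \eqref{C2}, fix $Z>0$ and $\epsilon>0$. If $w_k\le\epsilon$, the mass in $|z|\ge Z/2$ is $O(\epsilon^2/Z^2)$. If $w_k\geq\epsilon$, the mass in a slab of width $\delta$ tends to zero with $\delta$, uniformly in $k$, by (F2). So $u$ is confined.

Both cases contradict Proposition \ref{NoConf}. Therefore $M_c=\infty$, and Theorem \ref{Main} follows from Lemma \ref{Local}. \qed

\end{document}
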